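# Extreme nesting in random real algebraic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nest of a real algebraic hypersurface is a chain of components, each enclosing the previous one. For a Kostlan random hypersurface of degree $d$ in $\mathbb{RP}^n$ with $n\ge3$, we prove that the deepest nest has depth of order $(\log d)^{1/n}$. For larger $k$, up to order $\sqrt d$, a nest of depth $k$ occurs with probability $\exp(-\Theta(k^n))$. For plane curves the corresponding probability is $\exp(-\Theta(k^2/\log(\sqrt d/k)))$ when $C\log d\le k\le\sqrt d/\log d$. Earlier upper bounds on the typical depth were powers of $d$.

## 1. Introduction

The Kostlan polynomial of degree $d$ in $n+1$ variables is

$$P(x)=\sum_{|\alpha|=d}a_\alpha\sqrt{d!/\alpha!}\;x^\alpha,$$

where the $a_\alpha$ are independent standard Gaussians. Its zero set in $\mathbb{RP}^n$ is almost surely smooth, and is the standard model of a typical real algebraic hypersurface. The first part of Hilbert's sixteenth problem asks how the components of a hypersurface can be arranged. Its random version, proposed by Sarnak, asks how they are typically arranged; see [LL15, SW19, DL22].

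### 1.1. Overview of main results

We study the depth to which the components are nested. Bézout's theorem bounds the depth by $d/2$. Diatta and Lerario [DL22] showed that a Kostlan hypersurface is with high probability isotopic to one of degree $O(\sqrt{d\log d})$, which bounds its depth by the same quantity. They also showed that nests of depth proportional to $d$ are exponentially rare; see [Anc24] for curves in other surfaces. For plane curves, Bayraktar and Kişisel [BK21] bounded the expected number of ovals around a given point by $O(\sqrt d)$.

In the other direction, Gayet and Welschinger [GW14] showed that every fixed local arrangement appears with probability bounded below. Kişisel and Bayraktar [KB26] recently showed that, for plane curves, the expected number of nests of depth of order $\log\log d$ tends to infinity.

We determine the order of the depth in every dimension $n\ge2$, together with the order of the exponent in its upper tail.

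### 1.2. Deep nests

A component of $\{P=0\}$ is an *oval* if it bounds a domain whose closure lifts homeomorphically to $S^n$. This domain is its *interior*. A *nest of depth* $k$ is a sequence of $k$ ovals with increasing interiors. Let $\mathcal D$ be the largest depth of a nest. Throughout, $c$ and $C$ are positive constants depending only on $n$, and $d$ is large.

**Theorem 1.1.** *Let $n\ge3$. With probability tending to $1$ as $d\to\infty$,*

$$c(\log d)^{1/n}\le\mathcal D\le C(\log d)^{1/n}.$$

*Moreover, for $C(\log d)^{1/n}\le k\le c\sqrt d$,*

$$e^{-Ck^n}\le\mathbb P[\mathcal D\ge k]\le e^{-ck^n}.$$

**Theorem 1.2.** *Let $n=2$. For $C\log d\le k\le\sqrt d/\log d$,*

$$\exp\Big(-\frac{Ck^2}{\log(\sqrt d/k)}\Big)\le\mathbb P[\mathcal D\ge k]\le\exp\Big(-\frac{ck^2}{\log(\sqrt d/k)}\Big).$$

*The lower end of this range has the right order: $\mathcal D\ge c\log d$ with probability tending to $1$.*

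The upper bounds hold for the largest number of components separating two points of $S^n$, so they do not depend on the definition of an oval.

Both exponents have the order of the least Dirichlet energy of a function which falls from $k$ to $0$ between radii $k$ and $\sqrt d$, where distance is measured in wavelengths. For $n\ge3$ this energy is concentrated at scale $k$. For $n=2$ it is shared equally among all scales.

The main work is in the upper bounds. We first show that fitting many more than $k$ nested components into a ball of radius $k$ costs at least $e^{-k^n}$. For $n\ge3$, each larger component must cut through supercritical networks in about $k^{n-2}$ parallel slabs, and a weighted Peierls argument bounds the number of such components.

For $n=2$ the model is critical, and we need exponential tails for the number of nodal arcs crossing an annulus. In Bernoulli percolation these follow from the van den Berg–Kesten inequality. Here disjoint arcs can depend on the same randomness. We show that widely separated members of a family of arcs do so in very few places, and then apply Reimer's inequality to a sparse random part of the noise which misses those places.

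### Outline

Section 2 contains a decoupling lemma and the percolation results that we quote. In Section 3 we bound the nesting inside a ball. Theorem 1.1 is proved in Section 4. Section 5, which is independent of Section 4, contains the crossing estimates and the proof of Theorem 1.2.

## 2. Preliminaries

We set up the Gaussian field in Section 2.1 and collect tools from percolation in Section 2.2.

### 2.1. Gaussian estimates

Give $S^n$ the metric $\operatorname{dist}=\sqrt d\times\text{angle}$. Open balls $B(z,r)$, volumes and gradients refer to this metric. The field $f=P|_{S^n}$ has covariance $(x\cdot y)^d$. Let $Z\subset S^n$ be its zero set and $\|\cdot\|_*$ its Cameron–Martin norm. For $0<\theta<1$, the Cameron–Martin formula gives

$$\mathbb P[f+g\in E]\le e^{\|g\|_*^2/(2\theta)}\,\mathbb P[f\in E]^{1-\theta},\qquad \mathbb P[f+g\in E]\ge e^{-\|g\|_*^2/2}\,\mathbb P[f\in E]\ \text{ if }E=-E.\tag{2.1}$$

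Let $\Omega\supset S^n$ be the unit sphere of $\mathbb C^{n+1}$, with the uniform measure $\mu$ of total mass $\binom{n+d}{n}$. The monomials $\sqrt{d!/\alpha!}\,w^\alpha$ are orthonormal in $L^2(\mu)$. The Fubini–Study pseudometric $\Delta(\zeta,w)=\sqrt d\arccos|\langle\zeta,w\rangle|$ satisfies

$$|\langle\zeta,w\rangle|^d\le e^{-\Delta(\zeta,w)^2/2},\qquad\mu\{w:\Delta(\zeta,w)\le t\}\le Ct^{2n}.\tag{2.2}$$

For real points, $\Delta(x,y)=\operatorname{dist}(x,\{\pm y\})$. We have $(x\cdot z)^d\ge1/2$ when $\operatorname{dist}(x,z)\le1$. If points $z_i\in S^n$ have mutual $\Delta$-distances at least $1/2$, then

$$\Big\|\sum_ia_i(x\cdot z_i)^d\Big\|_*^2=\sum_{i,j}a_ia_j(z_i\cdot z_j)^d\le C\sum_ia_i^2.\tag{2.3}$$

Let $W$ be real white noise on $(\Omega,\mu)$. Comparing covariances, we may take

$$f(x)=\sqrt2\int_\Omega\operatorname{Re}\big(\langle x,w\rangle^d\big)\,W(dw).\tag{2.4}$$

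The $x$-derivatives of this kernel of any fixed order are at most $Ce^{-\Delta(x,w)^2/4}$. This follows by differentiating along geodesics, since $|\langle v,w\rangle|\le\Delta(x,w)/\sqrt d$ for a Euclidean unit vector $v\perp x$.

As is done for stationary fields in [MV20], we truncate the noise. Let $f_{z,\rho}$ be the integral (2.4) restricted to $\{w:\Delta(z,w)<2\rho\}$. For $1\le\rho\le\sqrt d$, the Sobolev inequality gives

$$\mathbb E\|f\|^2_{C^2(B(z,1))}\le C,\qquad\mathbb E\|f-f_{z,\rho}\|_{C^1(B(z,\rho))}\le Ce^{-c\rho^2},\tag{2.5}$$

where $\|\varphi\|_{C^1}=\sup(|\varphi|+|\nabla\varphi|)$. Call balls $B(z_i,\rho_i)$ *separated* if $\Delta(z_i,z_j)\ge2\rho_i+2\rho_j$ for $i\ne j$. The fields $f_{z_i,\rho_i}$ are then independent.

**Lemma 2.1.** *For every $\eta>0$ there is $\rho_*$ with the following property. Let $B_i=B(z_i,\rho_i)$, $1\le i\le q$, be separated, with $\rho_*\le\rho_i\le\sqrt d$. Let $E_i\subset C^1(B_i)$ be Borel sets, and suppose that for each $i$ the probability that $f$ is within $C^1$-distance $\rho_i^{-40}$ of $E_i$ is at most $\eta$. Then*

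$$\mathbb P[f\in E_i\text{ for all }i]\le(3\sqrt\eta)^q.$$

*Proof.* Put $f_i=f_{z_i,\rho_i}$ and $e_i=\rho_i^{40}\|f-f_i\|_{C^1(B_i)}$. By Cauchy–Schwarz, shifting $W$ by $h\in L^2(\mu)$ changes $e_i$ by at most

$$Ce^{-c\rho_i^2}\Big(\int e^{-c\Delta(z_i,w)^2}h(w)^2\,d\mu\Big)^{1/2}.$$

Also $\sum_ie^{-c\Delta(z_i,w)^2}\le C$ for every $w$. So for any index set $I$, the sum $\sum_{i\in I}e_i$ has mean at most $\theta|I|$ and Lipschitz constant at most $\theta\sqrt{|I|}$, where $\theta\to0$ as $\rho_*\to\infty$. For large $\rho_*$, Gaussian concentration gives

$$\mathbb P[e_i>1/2\text{ for all }i\in I]\le\eta^{|I|}.$$

Let $F_i$ be the event that $f_i$ is within $\rho_i^{-40}/2$ of $E_i$. These events are independent and have probability at most $2\eta$. If $f\in E_i$, then $F_i$ occurs or $e_i>1/2$. By Cauchy–Schwarz, the probability in the lemma is at most $\sum_I\eta^{|I|/2}(2\eta)^{(q-|I|)/2}\le(3\sqrt\eta)^q$. ∎

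### 2.2. Percolation estimates

Write $A(z;s,t)=\{x:s\le\operatorname{dist}(z,x)\le t\}$. A *circuit* in an annulus is a closed path surrounding its hole. Increasing events for a Gaussian field with nonnegative covariance are positively correlated [Pit82], and this applies to $f$ in a ball of radius $\sqrt d/2$. Combining it with the box-crossing theorem of Beliaev, Muirhead and Wigman gives the following.

**Theorem 2.2** ([BMW21]). *Let $n=2$ and $1\le s\le c\sqrt d$. With probability at least $c$, the set $\{f>0\}$ contains a circuit in $A(z;s,2s)$.*

Let $F$ be the Bargmann–Fock field on $\mathbb R^3$, which has covariance $e^{-|x-y|^2/2}$. Let $D(R)$ be the disk of radius $R$ about the origin in $\mathbb R^2\times\{0\}$. The next result is due to Duminil-Copin, Rivera, Rodriguez and Vanneuville.

**Theorem 2.3** ([DRRV23, Proposition 5.1]). *There is $b\ge1$ such that for every $\delta>0$ the following event has probability tending to $1$ along some sequence $R\to\infty$: all paths in $D(R)\cap\{F\ge R^{-4/3}\}$ of diameter at least $\delta R$ lie in one component of $\{F\ge R^{-2}\}\cap\{|x|\le bR\}$.*

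In [DRRV23] both levels are $R^{-3/2}$, the connection is made in a slab, and the field is truncated at a range which is a power of $R$. The version above follows because the truncation error in the ball is at most $R^{-10}$ with probability tending to $1$.

We also use two facts about finitely many independent variables, each taking finitely many values. An event $E$ *occurs $m$ times disjointly* if there are $m$ disjoint sets of variables, each of which forces $E$ by its values. By Reimer's inequality [Rei00], this has probability at most $\mathbb P[E]^m$. The second fact is the revealment bound of Schramm and Steif [SS10]. We repeat their proof because our variables are not bits.

**Lemma 2.4.** *Suppose a randomized algorithm decides $E$ and reveals each variable with probability at most $\delta$. Let $U$ contain each index independently with probability $\eta$. Let $Q$ be the conditional probability of $E$ given $U$ and the variables outside $U$. Then $\operatorname{Var}Q\le\delta/\eta^2$.*

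*Proof.* Let $\mathbf 1_E=\sum_S\phi_S$ be the Hoeffding decomposition, and let $g_j=\sum_{|S|=j}\phi_S$ for $j\ge1$. Let $\mathcal A$ be the information gathered by the algorithm and $V$ the set of revealed indices.

Given $\mathcal A$, each term of $g_j$ with $S\cap V\neq\varnothing$ depends on fewer than $j$ variables. It is therefore orthogonal to the terms with $S\cap V=\varnothing$. Hence

$$\operatorname{Var}(g_j\mid\mathcal A)\ge\sum_{|S|=j,\ S\cap V=\varnothing}\|\phi_S\|_2^2,$$

which gives $\|\mathbb E[g_j\mid\mathcal A]\|_2^2\le j\delta\|g_j\|_2^2$. Since $\|g_j\|_2^2=\mathbb E[\mathbf 1_E\,\mathbb E[g_j\mid\mathcal A]]$, we obtain $\|g_j\|_2^2\le j\delta$. Finally, $\operatorname{Var}Q=\sum_j(1-\eta)^j\|g_j\|_2^2\le\delta/\eta^2$. ∎

## 3. Local estimates

In Section 3.1 we bound the number of zeros on a geodesic by a random function $G$ and estimate the exponential moments of $G$. In Section 3.2 we use this to control the nesting within a ball.

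### 3.1. Zeros along geodesics

Define

$$H(x)=\int e^{-\Delta(x,w)^2/4}|P(w)|^2\,d\mu(w),\qquad G(x)=1+\log(1+H(x))+\log^+\frac1{|f(x)|}.$$

The reproducing formula $P(\zeta)=\int P(w)\langle\zeta,w\rangle^d\,d\mu(w)$, Cauchy–Schwarz and (2.2) give

$$|P(\zeta)|^2\le C\int e^{-\Delta(\zeta,w)^2/2}|P(w)|^2\,d\mu\le Ce^{\Delta(x,\zeta)^2/2}H(x)\qquad(\zeta\in\Omega).\tag{3.1}$$

We count zeros by complexifying and applying Jensen's formula, as in [DF88].

**Lemma 3.1.** *For $h\ge1$, a geodesic of length $2h$ centered at $x$ contains at most $Ch^2+G(x)$ zeros of $f$.*

*Proof.* Along the geodesic, $f$ is the entire function $\varphi(t)=P(x\cos(t/\sqrt d)+v\sin(t/\sqrt d))$. For $t=u+is$, the argument of $P$ has squared norm $\cosh(2s/\sqrt d)\le e^{2s^2/d}$. Its normalization $\zeta$ satisfies $\Delta(x,\zeta)\le|u|+|s|$. Thus $|\varphi(t)|^2\le Ce^{C|t|^2}H(x)$ by (3.1). Apply Jensen's formula on the disk $|t|\le eh$. ∎

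**Lemma 3.2.** *If $1\le h\le c\sqrt d$ and $U$ is covered by $q$ unit balls, then*

$$\mathbb E\exp\Big(ch^n\int_UG\Big)\le\exp(Cqh^{n+2}).$$

*In particular, for $s\ge1$,*

$$\mathbb P\Big[\int_{B(z,s)}G\ge Ch^2s^n\Big]\le\exp(-2s^nh^{n+2}).\tag{3.2}$$

*Proof.* It suffices to show that

$$\mathbb E\exp\Big(\frac14\sum_{i=1}^mG(x_i)\Big)\le e^{Cmh^2}\tag{3.3}$$

whenever $x_1,\dots,x_m$ have mutual $\Delta$-distances at least $1/h$. Indeed, cover $U$ by $Cqh^n$ balls of radius $1/h$ centered on a $1/h$-net. Divide them into $C$ classes, each consisting of balls at mutual $\Delta$-distance at least $1/h$. Within a class, apply Jensen's inequality to independent uniform points of the balls. Then combine the classes by Hölder's inequality.

The sum $\sum_iH(x_i)$ is a nonnegative quadratic form in the $a_\alpha$. Its trace is at most $Cm$, and its norm is at most $\sup_w\sum_ie^{-\Delta(x_i,w)^2/4}\le Ch^n$. Hence

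$$\mathbb E\exp\Big(ch^{-n}\sum_iH(x_i)\Big)\le e^{Cm}.\tag{3.4}$$

Since $1+H\le a^{-1}e^{aH}$ for $0<a\le1$, this gives $\mathbb E\prod_i(1+H(x_i))\le(Ch^n)^m$.

Next we bound the covariance matrix of the $f(x_i)$ from below by testing against a localized kernel, as in [NW91]. By the Funk–Hecke formula, the integral operator with kernel $(x\cdot y)^d$ acts on spherical harmonics of degree $l\le d$, $l\equiv d\pmod 2$, by scalars $\lambda_l$ with

$$\frac{\lambda_{l+2}}{\lambda_l}=\frac{d-l}{d+l+n+1}.$$

If $\epsilon\in\{0,1\}$ is the parity of $d$, then $\lambda_\epsilon=\int(x\cdot y)^{d+\epsilon}dy\ge c$. So $\lambda_l\ge ce^{-Cl^2/d}$ for $l\le d/2$.

Let $j=\lceil Kh\sqrt d\rceil$ for a large constant $K$, and define the polynomial

$$\psi(\cos\theta)=(\cos\theta)^\epsilon\Big(\frac{\sin j\theta}{j\sin\theta}\Big)^{2n}.$$

It has the parity of $d$ and degree at most $2nj\le d/2$. Moreover $\psi(1)=1$ and $|\psi(x\cdot y)|\le C(1+Kh\Delta(x,y))^{-2n}$. Given $a\in\mathbb R^m$, put $g(x)=\sum_ia_i\psi(x\cdot x_i)$. For large $K$, diagonal dominance gives $\sum_ia_ig(x_i)\ge|a|^2/2$. Cauchy–Schwarz gives $\int g^2\le C|a|^2$, and so $\|g\|_*^2\le e^{Ch^2}|a|^2$. Therefore

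$$\operatorname{Var}\sum_ia_if(x_i)\ge\frac{\big(\sum_ia_ig(x_i)\big)^2}{\|g\|_*^2}\ge e^{-Ch^2}|a|^2.$$

Each $f(x_i)$ thus has conditional variance at least $e^{-Ch^2}$ given the preceding ones. Conditioning successively, we get $\mathbb E\prod_i\max(1,|f(x_i)|^{-1/2})\le e^{Cmh^2}$. Now (3.3) follows from Cauchy–Schwarz. ∎

When $n=2$, Crofton's formula and Lemma 3.1 with $h=1$ also give

$$\operatorname{length}(Z\cap B(z,s))\le C\int_{B(z,s+1)}G.\tag{3.5}$$

### 3.2. Nesting in a ball

Each component of $Z$ divides $S^n$ into two parts. For $x,y\notin Z$, let $N(x,y)$ be the number of components separating $x$ from $y$. For a ball $B$, let $N(B)$ be the maximum of $N(x,y)$ over $x,y\in B\setminus Z$.

The components separating two given points are linearly ordered. If $B$ meets several of them, it contains a point before the first of these and a point beyond the last. Hence

$$\text{at most }N(B)\text{ of the components separating two given points meet }B.\tag{3.6}$$

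Let $N_k(x,y)$ be the number of components which avoid $B(x,k)\cup B(y,k)$ and separate these two balls. Lifting a nest to $S^n$ and using (3.6), we get, for $k\ge2$,

$$\mathcal D\le\sup N\le\max_{x,y}\big(N(B(x,k))+N(B(y,k))+N_k(x,y)\big),\tag{3.7}$$

where $(x,y)$ ranges over the $O(d^n)$ pairs from a $1$-net.

**Proposition 3.3.** *For $C\le k\le c\sqrt d$ and $o\in S^n$, we have $\mathbb P[N(B(o,k))>Ck]\le e^{-k^n}$.*

*Proof.* Let $s_i=2^{-i}k$ and $h_i=2^{in/(n+2)}$, so that $s_i^nh_i^{n+2}=k^n$. Let $I$ be the largest index with $h_I\le s_I$. Then $1\le s_I^2\le4k$. By (3.2) and a union bound over $C2^{in}$ balls for each $i$, with probability at least $1-e^{-k^n}$ we have

$$\int_{B(x,2s_i)}G\le Ch_i^2s_i^n\qquad\text{for all }x\in B(o,k),\ 0\le i\le I.$$

Assume this holds. Let $t\mapsto x_t$ be a geodesic from $x\in B(o,k)$ in a uniformly random direction. By Lemma 3.1, the number of its zeros with $t\in[s_i,2s_i]$ is at most

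$$\frac1{h_i}\int_{s_i}^{2s_i}\big(Ch_i^2+G(x_t)\big)\,dt.$$

Integrating in polar coordinates, we see that this has mean at most $Cs_ih_i=Ck2^{-2i/(n+2)}$. Lemma 3.1 with $h=2s_I$ bounds the number of zeros with $t\le s_I$ by $Cs_I^2+s_I^{-1}\int_{s_I}^{2s_I}G(x_t)\,dt$, which has mean at most $Ck$. So the mean number of zeros with $t\le2k$ is at most $Ck$.

Given $x,y\in B(o,k)$, choose $z$ uniformly in $B(o,k)$. The directions from $x$ and from $y$ to $z$ have bounded densities. So for some $z$, the broken geodesic from $x$ through $z$ to $y$ has at most $Ck$ zeros. It meets every component separating $x$ from $y$. ∎

## 4. Nesting depth in higher dimensions

In this section $n\ge3$, and we prove Theorem 1.1.

### 4.1. Upper bound

By (3.7) and Proposition 3.3, it remains to estimate $N_k(x,y)$. Rotate so that $x,y\in\mathbb R^3\times\{0\}$. Let $R$ be a large constant and $R\le k\le c\sqrt d$. For $v\in R\mathbb Z^{n-2}$ with $|v|\le k/4$, consider the parallel two-spheres

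$$\Pi_v=\Big\{\big(\sqrt{1-|v|^2/d}\;u,\ v/\sqrt d\big):u\in S^2\Big\}.$$

There are at least $c(k/R)^{n-2}$ of them. Each contains points $x_v,y_v$ within $k/2$ of $x,y$ respectively.

Let $\Lambda_v$ be a maximal subset of $\Pi_v$ with mutual intrinsic distances at least $R/100$. Two points of $\Lambda_v$, possibly equal, are *neighbors* if they are within $R/50$ of each other. This defines a graph of bounded degree on $\bigcup_v\Lambda_v$.

Given $\delta>0$, an *anchor* of $z\in\Lambda_v$ is a path in $\Pi_v$ which stays within $R/100$ of $z$, has diameter at least $2\delta R$, and on which $f\ge R^{-5/4}$. Call $z$ *good* if each of its neighbors has an anchor, and all anchors of its neighbors lie in one component of $\{f>0\}\cap B(z,2bR)$. Otherwise $z$ is *bad*.

**Lemma 4.1.** *For every $\beta>0$ one can choose $\delta$ and $R\ge200$ so that, for large $d$ and every $S\subset\bigcup_v\Lambda_v$,*

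$$\mathbb P[\text{all points of }S\text{ are bad}]\le\beta^{|S|}.$$

*Proof.* Fix $\eta>0$. Planar one-arm probabilities for $F$ at level $0$ decay polynomially [BG17]. By duality we can choose $\delta$ so that, for large $R$, the following has probability at least $1-\eta/4$: every disk of radius $R/200$ in $D(R)$ contains a path in $\{F\ge0\}$ of diameter at least $3\delta R$.

As in (2.3), there is a function of Cameron–Martin norm $O(R)$ which is at least $1$ on $D(R)$. So raising the level of these paths to $R^{-6/5}$ reduces the probability by $O(R^{-1/5})$. Choose a large $R$ for which this raised event and the event of Theorem 2.3 hold together with probability at least $1-\eta/2$.

Map $\{|p|\le bR\}\subset\mathbb R^3$ into $S^n$, using the exponential map of $\Pi_v$ at $z$ for the first two coordinates and a normal direction for the third. As $d\to\infty$, this map is asymptotically isometric, uniformly in $z$ and $v$. The pullback of $f$ converges in law to $F$ in the uniform norm, since the covariances converge and (2.5) gives tightness.

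The levels $R^{-6/5}>R^{-5/4}>R^{-4/3}>R^{-2}>0$ differ by much more than $(2bR)^{-40}$. So for large $d$, with probability at least $1-\eta$, the point $z$ is good for every function within $(2bR)^{-40}$ of $f$.

Every $S$ contains at least $|S|/C$ points whose balls $B(z,2bR)$ are separated, where $C$ does not depend on $R$ or $\eta$. Apply Lemma 2.1 and take $\eta$ small. ∎

**Proposition 4.2.** *For $C\le k\le c\sqrt d$ and $m\ge1$, we have $\mathbb P[N_k(x,y)\ge m]\le\exp(-cmk^{n-1})$.*

*Proof.* Let $a_z$ be a point on an anchor of $z$ if there is one, and let $a_z=z$ otherwise. Almost surely no $a_z$ lies in $Z$.

Fix $v$ and a component $\Sigma$ counted by $N_k(x,y)$. Let $K\subset\Pi_v$ be the union of the closed Voronoi cells of those $z\in\Lambda_v$ for which $a_z$ is on the same side of $\Sigma$ as $y$. Then $\partial K$ separates the disks of radius $k/4$ about $x_v$ and $y_v$. Since $\Pi_v$ is a sphere, some connected component $\gamma$ of $\partial K$ separates them. Let $S(\Sigma,v)$ be the set of $z\in\Lambda_v$ whose cells meet $\gamma$.

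The diameter of $\gamma$ is at least $ck$, and $\gamma$ lies within $C\operatorname{diam}\gamma$ of $x_v$ or $y_v$. So $S(\Sigma,v)$ is connected, has at least $ck/R$ points, and lies within $CR|S(\Sigma,v)|$ of $\{x_v,y_v\}$.

Each $z\in S(\Sigma,v)$ has two neighbors $z',z''$ such that $\Sigma$ separates $a_{z'}$ from $a_{z''}$. Therefore $z$ is bad, and $\Sigma$ meets $B(z,R)$.

Let $S$ be the union of the sets $S(\Sigma,v)$ over all $\Sigma$ and $v$, and let $Y_z=N(B(z,R))$. By (3.6), each $z$ belongs to at most $Y_z$ of these sets. If $N_k(x,y)\ge m$, it follows that

$$\sum_{z\in S}Y_z\ge t:=cm(k/R)^{n-1}.$$

There are at most $C_1^s$ possible sets $S$ of size $s$, with $C_1$ independent of $R$. To see this, fix an order on the $v$ and list the connected components of $S$ in that order. Their sizes $s_i$ can be chosen in at most $2^s$ ways. Since every $v$ occurs, their labels $v$ can also be chosen in at most $2^s$ ways. A component with a given label and size $s_i$ can be chosen in at most $Cs_i^2C^{s_i}$ ways.

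Join two points of $B(z,R)$ by geodesics to a uniform point of $B(z,1)$. Lemma 3.1 then gives $Y_z\le CR^2+C\int_{B(z,1)}G$. By Lemma 3.2 and Jensen's inequality, there is $\lambda=\lambda(R)>0$ such that $\mathbb E\exp(\lambda\sum_{z\in S}Y_z)\le2^{|S|}$ for every fixed $S$.

Take $\beta=1/(8C_1^2)$ in Lemma 4.1. A union bound and Cauchy–Schwarz give

$$\mathbb P[N_k(x,y)\ge m]\le\sum_{s\ge1}C_1^s\big(\beta^s2^se^{-\lambda t}\big)^{1/2}\le e^{-\lambda t/2}.\qquad∎$$

### 4.2. Lower bound

We use the barrier method of Nazarov and Sodin [NS09], keeping the remainder bounded on the whole ball.

**Lemma 4.3.** *There is a constant $K$ such that, for $o\in S^n$ and integers $1\le k\le c\sqrt d$,*

$$\mathbb P\big[(-1)^if\ge1\text{ on }\partial B(o,Ki)\text{ for }1\le i\le k+1\big]\ge e^{-Ck^n}.$$

*Proof.* Let $B=B(o,K(k+2))$. Let $\Lambda$ be a maximal subset of $B$ with mutual distances at least $1$, and let $i(z)$ be the integer nearest to $\operatorname{dist}(o,z)/K$. Put

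$$g(x)=\sum_{z\in\Lambda}(-1)^{i(z)}(x\cdot z)^d.$$

For $x\in\partial B(o,Ki)$, the terms with $\operatorname{dist}(x,z)<K/2$ have sign $(-1)^i$, and one of them has modulus at least $1/2$. For large $K$ the other terms total at most $1/4$. So $(-1)^ig(x)\ge1/4$. By (2.3), $\|g\|_*^2\le Ck^n$.

Choose $T\ge1$ so that $|f|\le T$ on a unit ball with probability at least $1/2$. The Gaussian correlation inequality [Roy14] states that symmetric convex events are positively correlated, so $\mathbb P[\sup_B|f|\le T]\ge2^{-Ck^n}$. By (2.1), the event $\sup_B|f-8Tg|\le T$ has probability at least $e^{-Ck^n}$. It implies the event in the lemma. ∎

*Proof of Theorem 1.1.* By (3.7) and Propositions 3.3 and 4.2,

$$\mathbb P[\mathcal D\ge Ck]\le Cd^ne^{-k^n}\qquad(C\le k\le c\sqrt d).$$

This gives both upper bounds.

If $f$ has opposite signs on two concentric spheres, then some component of $Z$ lies between them and separates them. So the event of Lemma 4.3 implies $\mathcal D\ge k$, which gives the lower bound on the tail.

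Finally, take $k=\lceil c(\log d)^{1/n}\rceil$ with $c$ so small that this event has probability at least $d^{-1/10}$. Choose $cd^{n/4}$ separated balls $B(z,\rho)$ with $\rho=d^{1/4}$. By (2.5), each of the independent fields $f_{z,\rho}$ satisfies the inequalities of Lemma 4.3 about $z$, with $3/4$ in place of $1$, with probability at least $d^{-1/10}/2$. With probability tending to $1$, one of them does so, and all of them are within $1/4$ of $f$ on their balls. Then $\mathcal D\ge k$. ∎

## 5. Plane curves

From now on $n=2$. Almost surely $Z$ is transversal to any fixed circle. Let $M(z;s,t)$ be the number of arcs of $Z\cap A(z;s,t)$ which join the two boundary circles, and put $M(z,s)=M(z;s,5s)$. In Sections 5.1–5.3 we prove that these crossing numbers have joint exponential moments. We deduce Theorem 1.2 in Section 5.4.

### 5.1. Regularity and finite-range approximation

Call an annulus *$\tau$-regular* if $|f|+|\nabla f|>\tau$ on it and $|f|+|\partial f|>\tau$ on its boundary, where $\partial$ is the tangential derivative. If its radii lie in $[1,r]$, with $r\le\sqrt d$ and $\tau\le1$, then

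$$\mathbb P[\text{the annulus is not }\tau\text{-regular}]\le Cr^2\sqrt\tau.\tag{5.1}$$

Indeed, by (2.5) the $C^2$ norm of $f$ near the annulus exceeds $\tau^{-1/4}$ with probability at most $Cr^2\sqrt\tau$. Otherwise, a point violating the first condition produces a disk of radius $\tau^{5/4}$ on which $|f|+|\nabla f|\le C\tau$. The set where this inequality holds has expected area $O(r^2\tau^3)$, so Markov's inequality applies. The boundary is treated in the same way, with expected length $O(r\tau^2)$.

On a $\tau$-regular annulus, a perturbation of $C^1$ norm less than $\tau$ changes $\{f>0\}$ only by an isotopy. Moreover, each crossing arc lies in its own component of $\{|f|\le\tau/2\}$. This component is a *strip*, whose two sides are crossings at the levels $\tau/2$ and $-\tau/2$.

Fix $o\in S^2$ and $C\le r\le c\sqrt d$. Put

$$\tau=r^{-30},\qquad L=C_0\sqrt{\log r},$$

with $C_0$ a large constant. Let $\Lambda$ be a maximal subset of $B(o,10r)$ with mutual distances at least $1$. Partition $\Omega$ according to the $\Delta$-nearest point $z\in\Lambda$, and let $\xi_z$ be the contribution of the cell of $z$ to (2.4). The $\xi_z$ are independent random polynomials. Take a smooth $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and set

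$$\tilde f(x)=\sum_{z\in\Lambda}\chi\big(\operatorname{dist}(x,z)/L\big)\,\xi_z(x).$$

For $x\in B(o,9r)$, the kernel of $f-\tilde f$ is supported where $\Delta(x,w)\ge L/5$. As in (2.5), the expected supremum of $|f-\tilde f|$ is at most $Cr^2e^{-cL^2}\le r^{-40}$. Gaussian concentration gives

$$\mathbb P\Big[\sup_{B(o,9r)}|f-\tilde f|\ge\tau/4\Big]\le e^{-r^3}.\tag{5.2}$$

There is room to spare in this bound, so we may round each $\xi_z$ to take finitely many values and keep (5.2). Note that $\tilde f(x)$ depends only on the $\xi_z$ with $\operatorname{dist}(x,z)<L$.

Let $s\ge1$ and $A(z;s,2s)\subset B(o,9r)$. Theorem 2.2 and (5.1) give

$$\mathbb P\big[\{f>\tau/2\}\text{ contains a circuit in }A(z;s,2s)\big]\ge c.\tag{5.3}$$

Applying this to $-f$ and using (5.2), we find a constant $p<1$ with

$$\mathbb P\big[\{\tilde f>0\}\text{ crosses }A(z;s,2s)\big]\le p.\tag{5.4}$$

Let $s_j=10L\cdot2^j$, and let $j_1$ be the largest $j$ with $s_j\le r/20$.

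**Lemma 5.1.** *With probability at least $1-r^{-10}$:*

1. *$Z$ has length at most $CL^2$ in every ball of radius $5L$ centered in $B(o,9r)$;*
2. *$M(w,s_j)\le(\log r)^2$ for all $w\in\Lambda\cap B(o,6r)$ and $0\le j\le j_1$.*

*Proof.* By (3.2), (3.5) and a union bound, part 1 fails with probability at most $r^{-20}$. Assume that it holds, that $|f-\tilde f|<\tau/4$, and that all the annuli $A(w;s_j,2s_j)$ are $\tau$-regular.

Suppose one of them has more than $(\log r)^2$ crossing arcs. Select $\lfloor(\log r)^2/(q+1)\rfloor$ strips, with at least $q$ crossing arcs between any two of them in either direction around the annulus. If the positive sides of two selected strips come within $2L$ of each other, they are joined in the annulus by a path of length at most $4L$. This path meets at least $q$ crossing arcs, which then have total length at least $qL$ in a ball of radius $5L$. For a suitable $q\le CL$ this contradicts part 1.

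The selected positive sides therefore depend on disjoint sets of variables. So the event in (5.4) occurs at least $c(\log r)^{3/2}$ times disjointly. Reimer's inequality, (5.1) and a union bound over the $O(r^2\log r)$ annuli finish the proof. ∎

### 5.2. Six-arm points

We show that there are few places where six long arcs come together. We first modify the field near such a place to create a branching, and then count branchings by planarity. This follows the scheme of Burton and Keane [BK89]. As in [Sev22], a Cameron–Martin shift takes the place of finite energy.

A *chord* of a closed disk $D$ is a component of $Z\cap D$ with endpoints on $\partial D$. Three chords form a *triangle* if none separates the other two. Their endpoints then appear on $\partial D$ in the cyclic order $1,1,2,2,3,3$.

**Lemma 5.2.** *Fix a triangle in $D$. Let $B,B'$ be closed disks in the interior of $D$, each of whose interiors meets all three chords. Let $X$ be the union of $B$ and the parts of the three chords between their first and last visits to $B$. Define $X'$ likewise. Then $X\cap X'\ne\varnothing$.*

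*Proof.* Removing $X$ from the chords leaves six disjoint tails from $\partial B$ to $\partial D$. If $X\cap X'=\varnothing$, then $B'$ meets exactly one tail of each chord. Since $B'$ is connected and avoids $B$, the tails it meets are consecutive in the cyclic order. But any three consecutive tails include both tails of some chord. ∎

Call $z\in\Lambda\cap B(o,5r)$ a *star* if the following holds for every $0\le j\le j_1$ and every $w\in\Lambda$ with $\operatorname{dist}(z,w)\le s_j/2$: the disk $\overline{B(w,5s_j)}$ has a triangle whose chords all meet $B(z,4L)$.

Below, $o(1)\to0$ as $r\to\infty$, uniformly in $d$.

**Lemma 5.3.** *The expected number of stars is at most $r^{o(1)}$.*

*Proof.* Since $|\Lambda|\le Cr^2$, it suffices to count on the event of Lemma 5.1. By the coarea formula, each star $z$ is the center of a closed disk $B_z$, of radius between $4L$ and $5L$, whose boundary meets $Z$ transversally in at most $CL$ points. So $Z$ makes at most $CL$ excursions outside $B_z$.

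Let $J(z)$ be the set of $j\in[1,j_1+3]$ such that the maximal distance from $z$ of some excursion lies in $(s_{j-1},s_j]$. Then $|J(z)|\le CL$, and there are at most $(\log r)^{CL}$ possible sets $J(z)$.

Fix $J$. Let $\nu_j$ be the least number of balls of radius $s_j$ which cover the stars with $J(z)=J$. Clearly $\nu_{j_1}\le C$ and $\nu_{j-1}\le C\nu_j$. We claim that

$$\nu_i\le C(\log r)^6\nu_j\qquad\text{if }0\le i<j\le j_1\text{ and }J\cap(i,j+3]=\varnothing.\tag{5.5}$$

Cover these stars by $C\nu_j$ balls $B(w,s_j/2)$ with $w\in\Lambda$. For each $w$, at most $M(w,s_j)$ chords of $\overline{B(w,5s_j)}$ meet $B(w,s_j)$. So the stars in $B(w,s_j/2)$ use at most $(\log r)^6$ triangles. For such a star $z$, an excursion contained in $\overline{B(w,5s_j)}$ stays within $s_{j+3}$ of $z$, and hence within $s_i$ of $z$. By Lemma 5.2, two stars using the same triangle are within $2s_i$ of each other. This proves (5.5).

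Now descend from $j=j_1$ to $j=0$. If $J$ meets $[j,j+3]$, step down by one. This happens at most $4|J|$ times. Otherwise use (5.5) to jump to the next element of $J\cup\{0\}$. This happens at most $|J|+1$ times. Thus $\nu_0\le(\log r)^{CL}$.

A ball of radius $s_0$ contains at most $CL^2$ points of $\Lambda$. Summing over $J$, we find at most $(\log r)^{CL}=r^{o(1)}$ stars. ∎

**Lemma 5.4.** *The expected number of $z\in\Lambda\cap B(o,5r)$ with $M(z;L,r/2)\ge6$ is at most $r^{o(1)}$.*

*Proof.* Fix $z$. On each circle about $z$ of radius $L+1,\dots,L+\lfloor L\rfloor$, fix points with spacing between $1/2$ and $1$. By (3.4), the sum of $H$ over all these points is at most $CL^2$, except with probability $e^{-L^2}$. In that case one circle, with points $z_i$, has $\sum_iH(z_i)\le CL$. By (3.1) there are positive integers $a_i$ with $\sum_ia_i^2\le CL$ such that $f+g>0$ on this circle, where

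$$g(x)=\sum_ia_i(x\cdot z_i)^d.$$

The function $g$ belongs to a deterministic family of size $e^{CL}$, and $\|g\|_*^2\le CL$ by (2.3). On $B(z,r)$ we have $g\ge0$, and on $B(z,r)\setminus B(z,3L)$ we have $g\le CLe^{-L^2/2}<\tau/4$.

Suppose in addition that $A(z;L,r/2)$ is $\tau$-regular and has at least six crossing arcs. We claim that $z$ is a star for $f+g$.

Take six strips, and choose their positive and negative sides alternately. Let $D$ be one of the disks in the definition of a star, so that $B(z,4L)\subset D\subset B(z,r/2)$. Follow the six paths from $\partial B(z,L)$ until they first hit $\partial D$. Their endpoints alternate in sign around $\partial D$. For $f+g$, the three positive paths and the circle form a connected positive set. Each negative path remains negative after its last visit to $\overline{B(z,3L)}$.

The chords of $f+g$ divide $D$ into regions. In each region $f+g$ has constant sign along $\partial D$, because closed nodal loops do not separate points of $\partial D$. The positive set lies in one region $O$. Each negative path is therefore separated from $O$ by a chord bounding $O$. These three chords are distinct because the endpoints alternate. They form a triangle because they bound the same region. Each meets $B(z,4L)$ because this ball has points on both sides of it. This proves the claim.

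By (2.1) and (5.1), for any $\theta\in(0,1)$,

$$\mathbb P[M(z;L,r/2)\ge6]\le r^{-10}+e^{CL/\theta}\,\mathbb P[z\text{ is a star}]^{1-\theta}.$$

Sum over $z$. By Hölder's inequality and Lemma 5.3, the sum is at most $r^{2\theta+o(1)}$. Since $\theta$ is arbitrary, the lemma follows. ∎

### 5.3. Crossing estimates

The next proof freezes most of the noise and treats it as an environment. That crossing probabilities barely depend on an environment was shown for Voronoi percolation in [AGMT16]; here it follows from Lemma 2.4.

**Proposition 5.5.** *For $C\le r\le c\sqrt d$ and integers $m\ge1$,*

$$\mathbb P[M(o,r)\ge7m]\le e^{-cm}+r^{-c}.$$

*Proof.* Let $E$ be the event that $\{\tilde f>0\}$ crosses $A(o;2r,4r)$. To decide $E$, choose $u$ uniformly in $[2r,4r]$ and explore the positive components in this annulus which meet $\partial B(o,u)$. Do this one unit ball at a time, revealing the variables which affect that ball.

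The variable $\xi_z$ is revealed only if $B(z,2L)$ meets the circle or is joined to it by a positive path. The circle comes within $\sqrt r$ of $z$ with probability $O(r^{-1/2})$. Otherwise, such a path crosses $c\log r$ annuli $A(z;s,2s)$ with $s=4^ir^{1/4}$. These crossing events are independent. By (5.4), each variable is therefore revealed with probability at most $r^{-a}$, for some constant $a>0$.

Let $U$ contain each point of $\Lambda$ independently with probability $r^{-a/4}$, and define $Q$ as in Lemma 2.4. Then $\mathbb EQ\le p$ and $\operatorname{Var}Q\le r^{-a/2}$. By Lemma 5.4, (5.1) and (5.2), all of the following hold outside an event of probability $r^{-c}$:

- $Q\le(1+p)/2$;
- no $z\in U\cap B(o,5r)$ has $M(z;L,r/2)\ge6$;
- $A(o;r,5r)$ is $\tau$-regular, and $|f-\tilde f|<\tau/4$ on it.

Suppose also that $M(o,r)\ge7m$. Select $m$ strips with at least six crossing arcs between any two of them in either direction. Their positive sides contain $m$ paths realizing $E$.

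If $z$ is at distance less than $L$ from two of these paths, then $B(z,L)$ meets six crossing arcs of $A(o;r,5r)$. Hence $M(z;L,r/2)\ge6$, and so $z\notin U$. Thus, given $U$ and the variables outside $U$, the event $E$ occurs $m$ times disjointly in the variables of $U$. By Reimer's inequality, this has conditional probability at most $Q^m$. ∎

**Proposition 5.6.** *Let $1\le\rho_i\le c\sqrt d$ for $1\le i\le q$, and suppose the balls $B(z_i,10\rho_i)$ are separated. Then*

$$\mathbb E\exp\Big(c\sum_{i=1}^qM(z_i,\rho_i)\Big)\le C^q.$$

*Proof.* Call a pair $(z,\rho)$ *crowded* if $M(z,\rho)\ge K$. Fix a small $\beta>0$. By Proposition 5.5, (5.1) and Lemma 2.1, we can choose $K$ and $\rho_0$ so that any $s$ pairs with $\rho_0\le\rho\le c\sqrt d$ and separated balls $B(z,5\rho)$ are all crowded with probability at most $\beta^s$.

Write $M_i=M(z_i,\rho_i)$, and let $m$ be an integer with $100\le m\le\rho_i/\rho_0$. Take a maximal set with mutual distances at least $\rho_i/m$. Two of its points are adjacent if their Voronoi cells meet, and a point $z$ is crowded if $(z,\rho_i/m)$ is. Let $\Gamma$ be the connected set of $O(m)$ points whose cells meet $\partial B(z_i,3\rho_i)$. Let $S$ be the union of the clusters of crowded points in $B(z_i,5\rho_i)$ which meet $\Gamma$.

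If $|S|<m/10$, every arc counted by $M_i$ meets the cell of an uncrowded point which belongs to $\Gamma$ or is adjacent to $S$. Fewer than $K$ of the arcs meet each such cell. So $M_i\le CKm$.

For $s\ge m/10$ there are at most $C^s$ possible sets $S$ of size $s$. Each contains $cs$ points with separated balls, and balls belonging to different $i$ are automatically separated. For small $\beta$, a union bound gives

$$\mathbb P[M_i>CKm_i\text{ for all }i\in I]\le\prod_{i\in I}e^{-m_i}$$

for every index set $I$ and all integers $100\le m_i\le\rho_i/\rho_0$. Summing over the $m_i$, we see that for each constant $C'$ there is $c'>0$ with

$$\mathbb E\exp\Big(c'\sum_i\min(M_i,C'\rho_i)\Big)\le C^q.$$

For the larger values, (3.5) gives $\rho_iM_i\le C\int_{B(z_i,6\rho_i)}G$. By Lemma 3.2, there is $C'$ such that $\mathbb E\exp\big(c\sum_{i\in I}\rho_i(M_i-C'\rho_i)\big)\le1$ for every $I$. Summing over $I$ gives

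$$\mathbb E\exp\Big(c\sum_i(M_i-C'\rho_i)^+\Big)\le2^q.$$

Combine the last two displays by Cauchy–Schwarz. ∎

### 5.4. Nesting depth

*Proof of Theorem 1.2.* Write $\ell=\log(\sqrt d/k)$.

*Upper bound.* Fix $x,y\in S^2$ and $C\le m\le k$. Set

$$\rho(z)=\frac1m\max\big(k,\operatorname{dist}(z,\{\pm x,\pm y\})\big).$$

This function is $1/m$-Lipschitz for $\Delta$. Take a maximal family of disjoint balls $B(z_i,\rho(z_i)/3)$, and write $\rho_i=\rho(z_i)$. The balls $B(z_i,\rho_i)$ cover $S^2$, and their number is at most $C\int\rho^{-2}\le Cm^2\ell$. They can be divided into $C$ classes, each satisfying the hypothesis of Proposition 5.6.

Let $\Sigma$ be counted by $N_k(x,y)$. Its diameter is at least $ck$, and it lies within $C\operatorname{diam}\Sigma$ of $x$ or $y$. So every covering ball that it meets has radius at most $C\operatorname{diam}\Sigma/m$. It follows that $\Sigma$ meets at least $cm$ of these balls, and crosses $A(z_i;\rho_i,5\rho_i)$ for each of them. Hence

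$$cm\,N_k(x,y)\le\sum_iM(z_i,\rho_i).$$

By Proposition 5.6 and the inequalities of Hölder and Markov,

$$\mathbb P[N_k(x,y)\ge k]\le\exp(Cm^2\ell-cmk).$$

Take $m$ to be a small multiple of $k/\ell$, which is allowed because $k\ge C\log d$. The right side becomes $\exp(-ck^2/\ell)$. By (3.7) and Proposition 3.3,

$$\mathbb P[\mathcal D\ge Ck]\le Cd^2\exp(-ck^2/\ell).$$

Since $\ell\le\log d$, the factor $Cd^2$ is absorbed when $k\ge C\log d$. Rescaling $k$ by a constant gives the stated bound.

*Lower bound.* Use $\tilde f$ with $r=c\sqrt d$. We may assume that $k$ is an integer. Let $m=\lceil100k/\ell\rceil$, and for $0\le i\le k$ put

$$u_i=ke^{\ell/2}(1+1/m)^i,\qquad A_i=\{z:|\operatorname{dist}(o,z)-u_i|\le u_i/(10m)\}.$$

We have $\ell\ge\log\log d$ and $u_k\le e^{-\ell/4}\sqrt d$, so these annuli lie in $B(o,r)$. Their widths and mutual distances are at least $c\ell e^{\ell/2}$, which exceeds $2L$ for large $d$.

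Put $s=u_i/(20m)$, and place $O(m)$ points around $\partial B(o,u_i)$ with spacing close to $3s/2$. Circuits in the annuli $A(z;s,2s)$ about consecutive points intersect, so their union contains a circuit in $A_i$. By (5.3) and positive correlation, $\{(-1)^if>\tau/2\}$ contains a circuit in $A_i$ with probability at least $e^{-Cm}$.

By (5.2), a bound of the same form holds for $\{(-1)^i\tilde f>\tau/4\}$. These $k+1$ events are independent. Using (5.2) once more, we find that $f$ has circuits of alternating signs in $A_0,\dots,A_k$ with probability at least

$$e^{-Cmk}-e^{-r^3}\ge\exp(-Ck^2/\ell).$$

Between consecutive circuits there is an oval surrounding $o$, so $\mathcal D\ge k$.

For the last assertion, use instead the $c\log d$ annuli $A(o;s,2s)$ with $s=4^i\sqrt r\le r$. By (5.2) and (5.3), the $i$th contains a circuit with $(-1)^i\tilde f>\tau/4$ with probability at least $c$, independently of the others. Group the annuli into consecutive pairs. By the law of large numbers, both circuits are present in a positive proportion of the pairs with probability tending to $1$. By (5.2), these pairs give $c\log d$ nested ovals. ∎

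## 6. Further questions

Our results leave the constants open. Does $\mathcal D/(\log d)^{1/n}$ converge in probability for $n\ge3$, and does $\mathcal D/\log d$ converge for $n=2$?

What is the depth for random spherical harmonics, or for the real Fubini–Study ensemble? Their covariances oscillate and decay slowly, so the percolation estimates used here are not available.

## Notation

- $\mathcal D$ is the largest depth of a nest (Section 1.2).
- $f$ is the Kostlan field on $S^n$, and $Z$ is its zero set (Section 2.1).
- $\operatorname{dist}$ and $\Delta$ are the spherical and Fubini–Study distances, multiplied by $\sqrt d$ (Section 2.1).
- $G$ bounds the number of zeros on geodesics (Section 3.1).
- $N(x,y)$, $N(B)$ and $N_k(x,y)$ count separating components (Section 3.2).
- $M(z;s,t)$ counts arcs crossing $A(z;s,t)$, and $M(z,s)=M(z;s,5s)$ (Section 5).
- $\tilde f$ is an approximation of $f$ built from independent variables of range $L$ (Section 5.1).
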